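\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\W}{\mathbf{W}_{1,p}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\spt}{supp}
\DeclareMathOperator{\dist}{dist}

\title{Uniqueness of solutions to quasilinear elliptic equations with several sub-natural growth terms and general measure data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the positive $p$-superharmonic solutions of
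\[
-\Delta_{p}u=\sum_{m=1}^{M}\sigma_{m}u^{q_{m}}+\mu\quad\text{in }\R^{n},
\]
where $1<p<n$, $0<q_{m}<p-1$, and $\sigma_{m}$ and $\mu$ are arbitrary nonnegative Radon measures. For each prescribed lower limit at infinity there is at most one solution, and there is one exactly when the relevant potentials of Wolff type are not identically infinite. No energy condition is imposed, and $\mu$ may charge sets of zero $p$-capacity. The main step is a comparison principle, which shows that a nonnegative entire $p$-superharmonic function is determined by its Riesz measure and its infimum. As a further application, we prove that renormalized solutions of the Dirichlet problem for the $p$-Laplacian are unique for every finite signed measure.
\end{abstract}

\section{Introduction and main results}

The subject of this paper is the problem
\begin{equation}\label{eq:main}
\begin{cases}
\displaystyle
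-\Delta_{p}u=\sum_{m=1}^{M}\sigma_{m}u^{q_{m}}+\mu,\quad u>0\quad\text{in }\R^{n},\\
\displaystyle
\liminf_{|x|\to\infty}u(x)=\ell .
\end{cases}
\end{equation}
Here $\Delta_{p}u=\operatorname{div}(|\nabla u|^{p-2}\nabla u)$, $1<p<n$, $0<q_{m}<p-1$, $0\le\ell<\infty$, and the coefficients $\sigma_{m}$ and $\mu$ are nonnegative Radon measures. We show that \eqref{eq:main} never has more than one $p$-superharmonic solution.

Most of the earlier work concerns $M=1$ and $\ell=0$. Brezis and Kamin \cite{BK} proved existence and uniqueness of bounded solutions for $p=2$ and $\mu=0$. Finite energy solutions were treated by Cao and Verbitsky \cite{CV15} and by Seesanea and Verbitsky \cite{SV}. Hara and Seesanea \cite[Theorems 1.1 and 6.1]{HS} constructed a minimal solution for $\ell=0$ and any $M$, assuming that
\begin{equation}\label{cond:energy}
\int_{\R^{n}}(\W\mu)^{\gamma}\,d\mu
+\sum_{m=1}^{M}\int_{\R^{n}}(\W\sigma_{m})^{\frac{(\gamma+q_{m})(p-1)}{p-1-q_{m}}}\,d\sigma_{m}<\infty
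\end{equation}
for some $0<\gamma<\infty$. In this condition,
\[
\W\sigma(x):=\int_{0}^{\infty}\left(\frac{\sigma(B(x,r))}{r^{n-p}}\right)^{\frac{1}{p-1}}\frac{dr}{r}
\]
is the Wolff potential. They obtained uniqueness in the class of finite energy solutions when $\gamma=1$.

Energy conditions are not necessary for existence. Cao and Verbitsky \cite{CV17} introduced the intrinsic potential $\K_{1,p,q}\sigma$ (see Section \ref{sec:potentials}) and used it to characterize solvability for $M=1$, $\ell=0$ and $\mu=0$. Verbitsky \cite{V} extended this criterion to every $\mu$ and gave two-sided pointwise bounds for all solutions. Phuc and Verbitsky \cite{PV} then proved uniqueness under two restrictions: $\mu$ must vanish on sets of zero $p$-capacity, and the solutions must be \emph{reachable}, that is, limits of solutions with suitable compactly supported data. For linear operators and several terms, see the recent paper of Shwe, Hirata and Seesanea \cite{SHS} on bounded solutions.

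Both restrictions in \cite{PV} come from the equation
\begin{equation}\label{eq:basic}
-\Delta_{p}u=\mu\quad\text{in }\R^{n},\qquad \liminf_{|x|\to\infty}u(x)=0.
\end{equation}
Two questions about \eqref{eq:basic} are left open in \cite[Section 3]{PV}. Does it have a minimal solution whenever it is solvable? If $\mu$ vanishes on sets of zero capacity, is every solution minimal? The first is tied to the uniqueness problem for measure data in bounded domains \cite{DMOP,Kil}. There, uniqueness is known for measures that vanish on sets of zero capacity \cite{B6,BGO,KX}, for Dirac masses \cite{KV}, for $p=n$ \cite{GIS,DHM}, and for pairs of solutions that are assumed to be comparable \cite{DMOP,Gui}. To our knowledge, the general case with $p<n$, $p\neq2$, has remained open.

We remove both restrictions. Put
\begin{equation}\label{def:P}
P_{m}:=(\W\sigma_{m})^{\frac{p-1}{p-1-q_{m}}}+\K_{1,p,q_{m}}\sigma_{m},
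\qquad
\cP:=\ell+\W\mu+\sum_{m=1}^{M}P_{m}.
\end{equation}
Solutions, subsolutions and supersolutions are always $p$-superharmonic (see Definition \ref{def:sol}).

\begin{Thm}\label{thm:main}
Let $1<p<n$, $0<q_{m}<p-1$ and $0\le\ell<\infty$. Let $\sigma_{1},\dots,\sigma_{M},\mu$ be nonnegative Radon measures on $\R^{n}$, not all zero. The following are equivalent.
\begin{enumerate}
\item[\textup{(a)}] Problem \eqref{eq:main} has a supersolution.
\item[\textup{(b)}] None of the potentials $\W\mu$, $\W\sigma_{m}$, $\K_{1,p,q_{m}}\sigma_{m}$ $(1\le m\le M)$ is identically infinite.
\item[\textup{(c)}] Problem \eqref{eq:main} has exactly one solution.
\end{enumerate}
In this case, the solution $u$ lies below every supersolution and above every subsolution. Moreover, $u\approx\cP$ in $\R^{n}$, with constants depending only on $n$, $p$ and $q_{1},\dots,q_{M}$.
\end{Thm}

\begin{Rem}
(i) Condition (b) does not involve $\ell$. Hence the positive entire solutions of the equation, if there are any, form one increasing family indexed by $\ell\in[0,\infty)$.
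(ii) Under \eqref{cond:energy}, the minimal solution of \cite{HS} is the only solution with $\ell=0$. Thus the energy and Lorentz bounds of \cite{HS} hold for every such solution.
(iii) Uniqueness fails at the endpoint $q=p-1$. If $w$ solves \eqref{eq:basic} with a datum $0\le f\in C_{c}^{\infty}(\R^{n})$, $f\not\equiv0$, then all positive multiples of $w$ solve $-\Delta_{p}u=(w^{1-p}f)u^{p-1}$.
\end{Rem}

The new content of Theorem \ref{thm:main} is the uniqueness and the comparison with sub- and supersolutions. For $M=1$ and $\ell=0$, the existence criterion and the bound $u\approx\cP$ are due to \cite{CV17,V}, and we follow \cite{V} in extending them.

The proof rests on Theorem \ref{thm:comparison}. It states that nonnegative $p$-superharmonic functions in $\R^{n}$, with Riesz measures $\nu[u]$ and $\nu[v]$, satisfy
\[
\nu[u]\le\nu[v],\quad \inf u\le\inf v\quad\Longrightarrow\quad u\le v .
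\]
This answers both questions of \cite{PV} affirmatively for the $p$-Laplacian. We would like to test the equations with functions of $u/v$, in the tradition of \cite{BO,DS}. However, this quotient has no meaning on the set that carries the singular part of $\nu[u]$. We therefore average it on $\{v>k\}$ at the scale of the distance to $\{v\le k\}$. The construction is modelled on Lipschitz truncation \cite{AF}, which was combined with Muckenhoupt weights in \cite{Lew} and applied to uniqueness for $p=n$ in \cite{DHM}. In our setting the weak Harnack inequality shows that the resulting error is bounded in $k$, and this bound in turn forces the error to tend to zero. A De Giorgi iteration for $u/v$ then deals with the behavior at infinity.

We also apply the comparison principle to bounded open sets. Theorem \ref{thm:dirichlet} states that the renormalized solution of $-\Delta_{p}u=\mu$ with zero boundary values is unique for every finite signed measure $\mu$. The homogeneity of $\Delta_{p}$ is essential in our arguments, and we make no claim about the general monotone operators of \cite{DMOP,PV}.

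\subsection*{Organization of the paper}
Section \ref{sec:prelim} lists the known results that we need. Section \ref{sec:comparison} contains the comparison principle. Theorem \ref{thm:main} is deduced from it in Section \ref{sec:solutions}, and the Dirichlet problem is treated in Section \ref{sec:dirichlet}.

\subsection*{Notation}
\begin{itemize}
\item Balls are open, and $2B$ is the ball concentric with $B$ of twice the radius.
\item $|E|$ and $\mathbf{1}_{E}$ are the Lebesgue measure and the indicator function of $E$.
\item $\M^{+}(\R^{n})$ is the cone of nonnegative Radon measures on $\R^{n}$.
\item $r_{+}:=\max\{r,0\}$ and $T_{k}r:=\max\{-k,\min\{r,k\}\}$.
\item $a\approx b$ means $C^{-1}b\le a\le Cb$.
\end{itemize}
Integrals and infima with no indicated domain are taken over $\R^{n}$. The positive constants $c$ and $C$ may change from line to line. Throughout, $1<p<n$.

\section{Preliminaries}\label{sec:prelim}

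\subsection{Elementary inequalities}

For $X,Y\in\R^{n}$, put
\[
A(X):=|X|^{p-2}X,\qquad \E(X,Y):=(A(X)-A(Y))\cdot(X-Y).
\]
If $S:=|X|+|Y|>0$, we have the standard bounds
\begin{equation}\label{eq:alg1}
\E(X,Y)\ge cS^{p-2}|X-Y|^{2},\qquad |A(X)-A(Y)|\le CS^{p-2}|X-Y|,
\end{equation}
with constants depending only on $p$. Let $0<\epsilon<1$. Then either $|X-Y|\le\epsilon S$, in which case $2|Y|\ge(1-\epsilon)S$, or else $\E(X,Y)\ge c\epsilon^{2}S^{p}$. Consequently,
\begin{equation}\label{eq:alg2}
|X-Y|^{p}\le\epsilon^{p}S^{p}+C\epsilon^{-2}\E(X,Y),\qquad
S^{p}\le C\bigl(|Y|^{p}+\E(X,Y)\bigr).
\end{equation}

\subsection{$p$-superharmonic functions}

Our reference for this subsection is \cite[Chapters 3, 7, 10 and 21]{HKM}. A lower semicontinuous function $u\colon\R^{n}\to[0,\infty]$, $u\not\equiv\infty$, is $p$-superharmonic if it obeys the comparison principle with respect to $p$-harmonic functions on bounded domains. Each $T_{k}u$ then belongs to $W^{1,p}_{\loc}(\R^{n})$ and is a weak supersolution of the $p$-Laplace equation. The gradient $Du:=\lim_{k\to\infty}\nabla T_{k}u$ satisfies $|Du|^{p-1}\in L^{1}_{\loc}(\R^{n})$. The Riesz measure $\nu[u]\in\M^{+}(\R^{n})$ is defined by
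\[
\int A(Du)\cdot\nabla\varphi\,dx=\int\varphi\,d\nu[u]\qquad\forall\varphi\in C_{c}^{\infty}(\R^{n}).
\]

Such a function $u$ is quasicontinuous, and it is finite quasieverywhere (q.e.), that is, outside a set of zero $p$-capacity. The minimum principle gives $\liminf_{|x|\to\infty}u(x)=\inf u$. An inequality between two $p$-superharmonic functions that holds a.e.\ holds everywhere. The limit of an increasing sequence of $p$-superharmonic functions is $p$-superharmonic or identically infinite. Finally, the weak Harnack inequality says that, for every ball $B$,
\begin{equation}\label{eq:harnack}
\frac{1}{|B|}\int_{B}u^{s}\,dx\le C(n,p,s)\Bigl(\inf_{B}u\Bigr)^{s}
\qquad\text{if}\quad 0<s<s^{*}:=\frac{n(p-1)}{n-p}.
\end{equation}

\begin{Thm}[{\cite[Theorem 1.17]{KM92}, \cite[Theorem 3.1]{TW}}]\label{thm:compact}
Let $u_{j}$ be nonnegative $p$-superharmonic functions in $\R^{n}$. Then a subsequence converges a.e.\ to a function that is $p$-superharmonic or identically infinite. If $u_{j}\to u$ a.e.\ and $u$ is $p$-superharmonic, then $\nu[u_{j}]\to\nu[u]$ weakly.
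\end{Thm}

\subsection{Wolff potentials and intrinsic potentials}\label{sec:potentials}

The estimate in the next theorem is due to Kilpel\"ainen and Mal\'y \cite{KM94}. For the existence statement, see \cite[Section 3]{PV}.

\begin{Thm}\label{thm:KM}
There is $c_{K}=c_{K}(n,p)\ge1$ such that every nonnegative $p$-superharmonic function $u$ in $\R^{n}$ satisfies
\[
c_{K}^{-1}\W\nu[u]\le u-\inf u\le c_{K}\W\nu[u]\quad\text{in }\R^{n}.
\]
If $\omega\in\M^{+}(\R^{n})$ and $\W\omega\not\equiv\infty$, then there is a $p$-superharmonic function $u$ with $\nu[u]=\omega$ and $\inf u=0$.
\end{Thm}

Let $0<q<p-1$ and $\sigma\in\M^{+}(\R^{n})$. For a ball $B$, let $\varkappa(B)\in[0,\infty]$ be the least constant such that
\[
\|\W\omega\|_{L^{q}(B,d\sigma)}\le\varkappa(B)\,\omega(\R^{n})^{\frac{1}{p-1}}
\qquad\forall\omega\in\M^{+}(\R^{n}).
\]
The intrinsic potential of \cite{CV17} is
\[
\K_{1,p,q}\sigma(x):=\int_{0}^{\infty}
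\left(\frac{\varkappa(B(x,r))^{\frac{q(p-1)}{p-1-q}}}{r^{n-p}}\right)^{\frac{1}{p-1}}\frac{dr}{r}.
\]

\begin{Thm}[{\cite[Theorem 1.1]{CV17}, \cite[Lemma 3.3 and Corollary 3.6]{V}}]\label{thm:CV}
Let $0<q<p-1$ and $0\neq\sigma\in\M^{+}(\R^{n})$. Put $\theta=q/(p-1)$ and $P=(\W\sigma)^{1/(1-\theta)}+\K_{1,p,q}\sigma$. The following hold in $\R^{n}$, with constants depending only on $n$, $p$ and $q$.
\begin{enumerate}
\item[\textup{(i)}] If $w>0$ is $p$-superharmonic and $\nu[w]\ge w^{q}\sigma$, then $w\ge cP$.
\item[\textup{(ii)}] If $\W\sigma\not\equiv\infty$ and $\K_{1,p,q}\sigma\not\equiv\infty$, then there is a $p$-superharmonic function $U>0$ with $\nu[U]=U^{q}\sigma$, $\inf U=0$ and $U\approx P$.
\item[\textup{(iii)}] For every $\omega\in\M^{+}(\R^{n})$, we have $\W\bigl((\W\omega)^{q}\sigma\bigr)\le C(\W\omega)^{\theta}P^{1-\theta}$.
\end{enumerate}
\end{Thm}

No condition at infinity is needed in (i), since it is a consequence of the integral inequality $w\ge c_{K}^{-1}\W(w^{q}\sigma)$.

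\section{Comparison principle and its consequences}\label{sec:comparison}

All our results depend on the following theorem.

\begin{Thm}\label{thm:comparison}
Let $u$ and $v$ be nonnegative $p$-superharmonic functions in $\R^{n}$. If $\nu[u]\le\nu[v]$ and $\inf u\le\inf v$, then $u\le v$ in $\R^{n}$.
\end{Thm}

Until the proof of Theorem \ref{thm:comparison}, we fix a constant $L\ge2$ and $p$-superharmonic functions $u$ and $v$ in $\R^{n}$ such that
\begin{equation}\label{eq:standing}
v\ge1,\qquad 0\le u\le Lv,\qquad \nu[u]\le\nu[v].
\end{equation}
We write
\[
t:=\frac{u}{v},\qquad g:=|Du|+|Dv|,\qquad s:=\frac{p-1+s^{*}}{2}.
\]
The functions $t$ and $g$ are defined a.e., and $0\le t\le L$. Note that $p-1<s<s^{*}$.

\begin{Lem}\label{lem:levels}
For every ball $B$ and every $a>1$, there is a constant $C$, independent of $k$, such that
\begin{equation}\label{eq:levels}
\int_{B\cap\{v\ge k\}}g^{p}v^{-a}\,dx\le Ck^{1-a}\qquad\forall k\ge1.
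\end{equation}
Moreover, $t\in W^{1,p}_{\loc}(\R^{n})$ with $\nabla t=(Du-tDv)/v$, and $v^{\gamma}g^{p-1}\in L^{1}_{\loc}(\R^{n})$ whenever $0\le\gamma<(s^{*}-s)/p$.
\end{Lem}

\begin{proof}
Let $w$ be $u$ or $v$, and take $0\le\eta\in C_{c}^{\infty}(\R^{n})$ with $\eta=1$ on $B$. We test the supersolution $T_{j}w$ with $(j-T_{j}w)\eta$ and obtain
\[
\int_{B}|\nabla T_{j}w|^{p}\,dx\le j\int|Dw|^{p-1}|\nabla\eta|\,dx\le Cj.
\]
Since $\{v<j\}\subset\{u<Lj\}$, it follows that $\int_{B\cap\{v<j\}}g^{p}\,dx\le Cj$. Summation over the sets $\{2^{i}k\le v<2^{i+1}k\}$, $i\ge0$, gives \eqref{eq:levels}.

The functions $T_{Lj}u/T_{j}v$ belong to $W^{1,p}_{\loc}(\R^{n})$, are bounded by $L$, and converge to $t$ a.e. On $\{v<j\}$ their gradient is $(Du-tDv)/v$, which lies in $L^{p}(B)$ by \eqref{eq:levels} with $a=p$ and $k=1$. On $\{v\ge j\}$ their gradient is $j^{-1}\nabla T_{Lj}u$, whose $L^{p}(B)$ norm is $O(j^{1/p-1})$. This proves the assertion on $t$.

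Finally, $v^{\gamma}g^{p-1}\le g^{p}v^{-s/(p-1)}+v^{s+\gamma p}$ by Young's inequality. Both terms are locally integrable, by \eqref{eq:levels} and \eqref{eq:harnack}.
\end{proof}

Next, we enlarge the class of test functions.

\begin{Lem}\label{lem:test}
Let $f\in W^{1,p}(\R^{n})$ be nonnegative and compactly supported, with $\int|\nabla f|^{p}v^{s}\,dx<\infty$. Then $g^{p-1}|\nabla f|\in L^{1}(\R^{n})$ and
\[
0\le\int A(Du)\cdot\nabla f\,dx\le\int A(Dv)\cdot\nabla f\,dx .
\]
\end{Lem}

\begin{proof}
By \eqref{eq:harnack}, $v^{s}$ is an $A_{1}$ weight. Hence the Hardy--Littlewood maximal function $f^{*}$ of $|\nabla f|$ belongs to $L^{p}(\R^{n},v^{s}dx)$, by Muckenhoupt's theorem \cite{Muc}. For every ball $B$, H\"older's inequality and \eqref{eq:levels} give
\[
\int_{B}g^{p-1}f^{*}\,dx\le
\left(\int_{B}g^{p}v^{-\frac{s}{p-1}}\,dx\right)^{\frac{p-1}{p}}
\left(\int(f^{*})^{p}v^{s}\,dx\right)^{\frac1p}<\infty .
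\]
The asserted inequalities hold for the standard mollifications $f_{\epsilon}$ of $f$, because $0\le\nu[u]\le\nu[v]$. Since $|\nabla f_{\epsilon}|\le Cf^{*}$ and $\nabla f_{\epsilon}\to\nabla f$ a.e., dominated convergence completes the proof.
\end{proof}

The quotient $t$ is not known to have finite energy with respect to the weight $v^{s}$. The next lemma remedies this by a modification on $\{v>k\}$.

\begin{Lem}\label{lem:truncation}
Let $\tau\in W^{1,p}_{\loc}(\R^{n})$ with $1\le\tau\le L$, let $B$ be a ball, and let $k>\inf_{B}v$. Then there is $\tau_{k}\in W^{1,p}_{\loc}(\R^{n})$ with $1\le\tau_{k}\le L$ such that $\tau_{k}=\tau$ and $\nabla\tau_{k}=\nabla\tau$ a.e.\ on $\{v\le k\}$, and
\begin{equation}\label{eq:truncation}
\int_{B\cap\{v>k\}}|\nabla\tau_{k}|^{p}v^{s}\,dx\le C(n,p)\,k^{s}\int_{2B\cap\{v>k\}}|\nabla\tau|^{p}\,dx .
\end{equation}
\end{Lem}

\begin{proof}
The set $E=\{v\le k\}$ is closed and meets $B$. Put $d(x)=\dist(x,E)$. For $|z|<1$, the map $\Phi_{z}(x)=x+\frac12d(x)z$ is a homeomorphism of $\R^{n}$ that fixes each point of $E$ and satisfies
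\[
\tfrac12|x-y|\le|\Phi_{z}(x)-\Phi_{z}(y)|\le\tfrac32|x-y| .
\]
Therefore the operator
\[
Qf(x):=\frac{1}{|B(0,1)|}\int_{B(0,1)}f(\Phi_{z}(x))\,dz
\]
is continuous on $L^{p}_{\loc}(\R^{n})$. If $f$ is smooth, then $Qf$ is locally Lipschitz and $|\nabla Qf|\le\frac32Q(|\nabla f|)$ a.e. By approximation, $Q$ maps $W^{1,p}_{\loc}(\R^{n})$ into itself, with the same bound.

Set $\tau_{k}=Q\tau$. Then $1\le\tau_{k}\le L$ and $\tau_{k}=\tau$ on $E$, so that the gradients agree a.e.\ on $E$. For a.e.\ $x\notin E$, Jensen's inequality gives
\[
|\nabla\tau_{k}(x)|^{p}\le Cd(x)^{-n}\int_{B(x,d(x)/2)}|\nabla\tau(y)|^{p}\,dy .
\]
Let $x\in B\setminus E$ and $|x-y|<d(x)/2$. Then $y\in2B$, because $E$ meets $B$. Also $d(x)/2<d(y)<3d(x)/2$, so that $y\notin E$ and $x\in B(y,d(y))$. By Fubini's theorem,
\[
\int_{B\setminus E}|\nabla\tau_{k}|^{p}v^{s}\,dx\le
C\int_{2B\setminus E}|\nabla\tau(y)|^{p}
\left(d(y)^{-n}\int_{B(y,2d(y))}v^{s}\,dx\right)dy .
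\]
The ball $B(y,2d(y))$ contains a point where $v\le k$. Hence the expression in parentheses is at most $Ck^{s}$, by \eqref{eq:harnack}.
\end{proof}

From now on, we put
\[
\tau:=\max\{t,1\},\qquad e:=\E(Du,tDv)\,\mathbf{1}_{\{t>1\}}\ge0 .
\]
Lemma \ref{lem:levels} and the homogeneity of $A$ give
\begin{equation}\label{eq:identity}
\bigl(A(Du)-\tau^{p-1}A(Dv)\bigr)\cdot\nabla\tau=\frac{e}{v}\quad\text{a.e.}
\end{equation}
We now prove an inequality of Kato type, in which the singular parts of the Riesz measures leave no remainder.

\begin{Prop}\label{prop:kato}
Let $\phi\in C^{1}([1,L])$ be nondecreasing with $\phi(1)=0$, and put $\psi(r)=\int_{1}^{r}\rho^{p-1}\phi'(\rho)\,d\rho$. Let $\zeta\in W^{1,p}(\R^{n})$ be nonnegative, bounded and compactly supported, with $\int|\nabla\zeta|^{p}v^{s}\,dx<\infty$. Then $e/v\in L^{1}_{\loc}(\R^{n})$ and
\begin{equation}\label{eq:kato}
\int\zeta\phi'(\tau)\frac{e}{v}\,dx
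+\int\bigl(\phi(\tau)A(Du)-\psi(\tau)A(Dv)\bigr)\cdot\nabla\zeta\,dx\le0 .
\end{equation}
\end{Prop}

\begin{proof}
In this proof, constants may depend on $u$, $v$, $\phi$, $\zeta$ and the balls involved, but not on $k$ or $\epsilon$. For a ball $B$, put
\[
\delta_{k}(B):=k^{p-1}\int_{B\cap\{v>k\}}|\nabla\tau|^{p}\,dx .
\]
Since $|\nabla\tau|\le Lg/v$, estimate \eqref{eq:levels} with $a=p$ shows that $\sup_{k\ge1}\delta_{k}(B)<\infty$.

\smallskip\noindent
\textbf{Step 1.} We prove \eqref{eq:kato} up to an error term. Let $B\supset\spt\zeta$ and $k>\inf_{B}v$, and take $\tau_{k}$ from Lemma \ref{lem:truncation}. Since $0\le\phi\le\psi$, Lemma \ref{lem:test} applies both to $\zeta\phi(\tau_{k})$ and to $\zeta(\psi-\phi)(\tau_{k})$. Thus
\[
\int A(Du)\cdot\nabla(\zeta\phi(\tau_{k}))\,dx
\le\int A(Dv)\cdot\nabla(\zeta\phi(\tau_{k}))\,dx
\le\int A(Dv)\cdot\nabla(\zeta\psi(\tau_{k}))\,dx .
\]
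Expanding the first and last integrals, we get
\[
\int\zeta\phi'(\tau_{k})\bigl(A(Du)-\tau_{k}^{p-1}A(Dv)\bigr)\cdot\nabla\tau_{k}\,dx+J_{k}\le0,
\]
where
\[
J_{k}:=\int\bigl(\phi(\tau_{k})A(Du)-\psi(\tau_{k})A(Dv)\bigr)\cdot\nabla\zeta\,dx .
\]
On $\{v\le k\}$ we use \eqref{eq:identity}. On $\{v>k\}$ we use \eqref{eq:levels} with $a=s/(p-1)$ and \eqref{eq:truncation}, which give
\begin{align*}
\int_{B\cap\{v>k\}}g^{p-1}|\nabla\tau_{k}|\,dx
&\le\left(\int_{B\cap\{v>k\}}g^{p}v^{-\frac{s}{p-1}}dx\right)^{\frac{p-1}{p}}
\left(\int_{B\cap\{v>k\}}|\nabla\tau_{k}|^{p}v^{s}dx\right)^{\frac1p}\\
&\le Ck^{\frac{p-1-s}{p}}\left(k^{s}\int_{2B\cap\{v>k\}}|\nabla\tau|^{p}\,dx\right)^{\frac1p}
=C\delta_{k}(2B)^{\frac1p}.
\end{align*}
Therefore
\begin{equation}\label{eq:kato_error}
\int_{\{v\le k\}}\zeta\phi'(\tau)\frac{e}{v}\,dx+J_{k}\le C\delta_{k}(2B)^{\frac1p}.
\end{equation}
We have $g^{p-1}|\nabla\zeta|\in L^{1}(\R^{n})$ by Lemma \ref{lem:test}, and $\tau_{k}\to\tau$ a.e. Hence $J_{k}$ converges to the second integral in \eqref{eq:kato} as $k\to\infty$.

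\smallskip\noindent
\textbf{Step 2.} We show that the error tends to zero. The right-hand side of \eqref{eq:kato_error} is bounded in $k$. Choosing $\phi(r)=r-1$ and smooth cutoff functions $\zeta$, we conclude that $e/v\in L^{1}_{\loc}(\R^{n})$. The first inequality in \eqref{eq:alg2}, with $X=Du$ and $Y=tDv$, gives
\[
|\nabla\tau|^{p}\le\epsilon^{p}L^{p}g^{p}v^{-p}+C\epsilon^{-2}ev^{-p}.
\]
Together with \eqref{eq:levels}, this yields, for every ball $B$,
\[
\delta_{k}(B)\le C\epsilon^{p}+C\epsilon^{-2}\int_{B\cap\{v>k\}}\frac{e}{v}\,dx .
\]
The last integral tends to zero as $k\to\infty$, and $\epsilon\in(0,1)$ is arbitrary. Thus $\delta_{k}(B)\to0$. Now \eqref{eq:kato} follows from \eqref{eq:kato_error} for all admissible $\phi$ and $\zeta$.
\end{proof}

From \eqref{eq:kato} we derive a Caccioppoli estimate on the sets $\{t>\lambda\}$.

\begin{Lem}\label{lem:caccioppoli}
There are $\beta\in(p-1,s^{*})$ and $C$, depending only on $n$, $p$ and $L$, such that
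\begin{equation}\label{eq:caccioppoli}
\int\eta^{p}(t-\lambda)_{+}^{p+1}g^{p}v^{\beta-p}\,dx
\le C\int_{\{t>\lambda\}}v^{\beta}|\nabla\eta|^{p}\,dx
\end{equation}
for all $\lambda\in[1,2]$ and all nonnegative $\eta\in C_{c}^{\infty}(\R^{n})$.
\end{Lem}

\begin{proof}
Here all constants depend only on $n$, $p$ and $L$. Let $\phi(r)=(r-\lambda)_{+}^{p}$, and let $\psi$ be as in Proposition \ref{prop:kato}. Put
\[
h:=(t-\lambda)_{+}\le L,\qquad V:=\phi(\tau)A(Du)-\psi(\tau)A(Dv).
\]
Since $\psi\le L^{p-1}\phi$, we have $|V|\le Ch^{p}g^{p-1}$. For $\lambda\le r\le L$,
\[
\chi(r):=r^{p-1}\phi(r)-\psi(r)=(p-1)\int_{\lambda}^{r}\rho^{p-2}\phi(\rho)\,d\rho\ge c(r-\lambda)^{p+1}.
\]
At a point where $t>\lambda$, write $X=Du$, $Y=tDv$ and $S=|X|+|Y|\ge g$. Then
\[
V=h^{p}(A(X)-A(Y))+\chi(t)A(Dv).
\]
By \eqref{eq:alg1}, we have $|A(X)-A(Y)||Dv|\le CS^{p-1}|X-Y|\le Ce^{1/2}S^{p/2}$. By \eqref{eq:alg2}, we have $|Dv|^{p}\ge cS^{p}-Ce$. Hence Young's inequality and $h\le L$ give
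\begin{equation}\label{eq:coercive}
\begin{split}
V\cdot Dv&\ge ch^{p+1}S^{p}-Ch^{p+1}e-Ch^{p}e^{1/2}S^{p/2}\\
&\ge c_{1}h^{p+1}g^{p}-C_{1}h^{p-1}e .
\end{split}
\end{equation}
The resulting inequality is trivial where $t\le\lambda$.

Fix $0<\gamma<(s^{*}-s)/p$ with $\gamma C_{1}\le p$, and put $\beta=p-1+\gamma<s^{*}$. For $k>1$, the function $\zeta=\eta^{p}(T_{k}v)^{\gamma}$ is admissible in Proposition \ref{prop:kato}. We discard the nonnegative contribution of $\{v\ge k\}$ to the first integral in \eqref{eq:kato} and find that
\[
\int_{\{v<k\}}\eta^{p}v^{\gamma-1}\bigl(ph^{p-1}e+\gamma V\cdot Dv\bigr)\,dx
\le p\int\eta^{p-1}v^{\gamma}|V||\nabla\eta|\,dx .
\]
Inserting \eqref{eq:coercive} and letting $k\to\infty$, we obtain
\[
I:=\int\eta^{p}h^{p+1}g^{p}v^{\gamma-1}\,dx\le C\int\eta^{p-1}h^{p}g^{p-1}v^{\gamma}|\nabla\eta|\,dx .
\]
The right-hand side is finite by Lemma \ref{lem:levels}, so $I<\infty$. By H\"older's inequality,
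\[
I\le CI^{\frac{p-1}{p}}\left(\int hv^{\beta}|\nabla\eta|^{p}\,dx\right)^{\frac1p}.
\]
This implies \eqref{eq:caccioppoli}.
\end{proof}

\begin{Lem}\label{lem:degiorgi}
Let $\beta$ be as in Lemma \ref{lem:caccioppoli}, and let $0<\delta<1$. There is $\epsilon_{0}=\epsilon_{0}(n,p,L,\delta)>0$ with the following property. If $R>0$ and
\[
R^{-n}\int_{B(0,2R)\cap\{u>v\}}v^{\beta}\,dx\le\epsilon_{0},
\]
then $u\le(1+\delta)v$ a.e.\ in $B(0,R)$.
\end{Lem}

\begin{proof}
Let $\lambda$, $\eta$ and $h$ be as in the preceding proof. The function $H_{k}=h^{3}(T_{k}v)^{\beta/p}$ belongs to $W^{1,p}_{\loc}(\R^{n})$. Since $h\le L$ and $|\nabla t|\le Lg/v$, it satisfies
\[
|\nabla H_{k}|^{p}\le Ch^{p+1}g^{p}v^{\beta-p}.
\]
We apply the H\"older and Sobolev inequalities to $\eta H_{k}$, use \eqref{eq:caccioppoli}, and let $k\to\infty$. The result is
\begin{equation}\label{eq:sobolev}
\int\eta^{p}h^{3p}v^{\beta}\,dx\le
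C\,|\{t>\lambda\}\cap\spt\eta|^{\frac pn}\int_{\{t>\lambda\}}v^{\beta}|\nabla\eta|^{p}\,dx .
\end{equation}
For $j\ge0$, put
\[
B_{j}=B(0,(1+2^{-j})R),\quad \lambda_{j}=1+\delta(1-2^{-j}),\quad
y_{j}=R^{-n}\int_{B_{j}\cap\{t>\lambda_{j}\}}v^{\beta}\,dx .
\]
Because $v\ge1$, we have $|B_{j}\cap\{t>\lambda_{j}\}|\le R^{n}y_{j}$. In \eqref{eq:sobolev}, take $\lambda=\lambda_{j}$ and $\eta\in C_{c}^{\infty}(B_{j})$ with $\eta=1$ on $B_{j+1}$ and $|\nabla\eta|\le C2^{j}/R$. Since $h\ge\delta2^{-j-1}$ on $\{t>\lambda_{j+1}\}$, we get
\[
y_{j+1}\le C_{2}\delta^{-3p}2^{4pj}y_{j}^{1+\frac pn},\qquad C_{2}=C_{2}(n,p,L).
\]
Choose $\epsilon_{0}$ so that $C_{2}\delta^{-3p}\epsilon_{0}^{p/n}\le2^{-4n}$. By induction, $y_{j}\le2^{-4nj}\epsilon_{0}$ for all $j$. Hence $|B(0,R)\cap\{t>1+\delta\}|=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comparison}]
It suffices to show that $u-\inf u\le v-\inf v$, so we may assume that $\inf u=\inf v=0$. Theorem \ref{thm:KM} gives
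\[
u\le c_{K}\W\nu[u]\le c_{K}\W\nu[v]\le c_{K}^{2}v .
\]
Fix $\epsilon,\delta\in(0,1)$. The functions $\hat u=u/\epsilon$ and $\hat v=1+v/\epsilon$ satisfy \eqref{eq:standing} with $L=2c_{K}^{2}$. By \eqref{eq:harnack},
\[
R^{-n}\int_{B(0,2R)\cap\{\hat u>\hat v\}}\hat v^{\beta}\,dx
\le R^{-n}\int_{B(0,2R)}\hat u^{\beta}\,dx
\le C\Bigl(\inf_{B(0,2R)}\hat u\Bigr)^{\beta},
\]
and the right-hand side tends to zero as $R\to\infty$. Lemma \ref{lem:degiorgi} therefore applies for all large $R$, and $u\le(1+\delta)(v+\epsilon)$ a.e.\ in $\R^{n}$. Letting $\epsilon,\delta\to0$, we obtain $u\le v$ a.e., and hence everywhere.
\end{proof}

In particular, \eqref{eq:basic} has a well-defined solution operator.

\begin{Cor}\label{cor:green}
Let $\omega\in\M^{+}(\R^{n})$ and $\W\omega\not\equiv\infty$. There is exactly one $p$-superharmonic function $\G\omega$ with Riesz measure $\omega$ and infimum zero. If measures $\omega_{j}\in\M^{+}(\R^{n})$ are supported in a fixed ball $B$ and converge weakly to $\omega$, then a subsequence of $\{\G\omega_{j}\}$ converges to $\G\omega$ a.e.
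\end{Cor}

\begin{proof}
The first assertion follows from Theorems \ref{thm:KM} and \ref{thm:comparison}. For the second, note that the masses $\omega_{j}(\R^{n})$ are bounded. Theorem \ref{thm:KM} then gives
\[
\G\omega_{j}(x)\le C\dist(x,B)^{-\frac{n-p}{p-1}},\qquad x\notin\overline{B}.
\]
By Theorem \ref{thm:compact}, a subsequence converges a.e.\ to a $p$-superharmonic function with Riesz measure $\omega$. Its infimum is zero by the last bound, so it equals $\G\omega$.
\end{proof}

\section{Existence and uniqueness of solutions to \eqref{eq:main}}\label{sec:solutions}

In this section the data are as in Theorem \ref{thm:main}. We omit the terms with $\sigma_{m}=0$, so the sum over $m$ may be empty. For a Borel function $u\ge0$, we consider the Borel measure
\[
F(u):=\sum_{m=1}^{M}u^{q_{m}}\sigma_{m}+\mu .
\]

\begin{Def}\label{def:sol}
Let $u$ be a positive $p$-superharmonic function in $\R^{n}$ such that $F(u)$ is locally finite. We call $u$ a \emph{supersolution} of \eqref{eq:main} if $\nu[u]\ge F(u)$ and $\inf u\ge\ell$. We call it a \emph{subsolution} if $\nu[u]\le F(u)$ and $\inf u\le\ell$. A \emph{solution} is a function that is both.
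\end{Def}

The next lemma adapts an argument from \cite[Section 4]{V}.

\begin{Lem}\label{lem:absorb}
Assume condition \textup{(b)} of Theorem \ref{thm:main}. Then $\cP<\infty$ a.e. If $u\ge0$ is $p$-superharmonic in $\R^{n}$ and $\inf u\le\ell$, then $F(u)$ is locally finite and
\begin{equation}\label{eq:absorb}
\ell+c_{K}\W F(u)\le\tfrac12u+C_{0}\cP\quad\text{in }\R^{n},
\end{equation}
where $C_{0}$ depends only on $n$, $p$ and $q_{1},\dots,q_{M}$.
\end{Lem}

\begin{proof}
By Theorems \ref{thm:KM} and \ref{thm:CV}(ii), each of $\W\mu$ and $P_{m}$ is comparable to a $p$-superharmonic function. Hence $\cP<\infty$ a.e.

Put $\omega=\nu[u]$ and $\theta_{m}=q_{m}/(p-1)$. By Theorem \ref{thm:KM}, we have $u\le\ell+c_{K}\W\omega$ and $\W\omega\le c_{K}u$. We use the bound $\W(\omega_{1}+\omega_{2})\le C(\W\omega_{1}+\W\omega_{2})$, Theorem \ref{thm:CV}(iii), and Young's inequality. For every $\epsilon>0$ they give
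\begin{align*}
\W(u^{q_{m}}\sigma_{m})
&\le C\ell^{\theta_{m}}\W\sigma_{m}+C(\W\omega)^{\theta_{m}}P_{m}^{1-\theta_{m}}\\
&\le C(\ell+u)^{\theta_{m}}P_{m}^{1-\theta_{m}}
\le\epsilon(\ell+u)+C(\epsilon)P_{m}.
\end{align*}
Summing over $m$ and taking $\epsilon$ small, we obtain \eqref{eq:absorb}. In particular, $\W F(u)$ is finite at some point, and so $F(u)$ is finite on every ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If the sum over $m$ is empty, all assertions follow from Theorems \ref{thm:KM} and \ref{thm:comparison}, and the solution is $\ell+\G\mu$. We may thus assume that $\sigma_{1}\neq0$. Clearly (c) implies (a).

\smallskip\noindent
\textbf{Step 1.} We show that (a) implies (b). Every supersolution $v$ satisfies
\begin{equation}\label{eq:lower}
v\ge c\cP\quad\text{in }\R^{n},
\end{equation}
by Theorems \ref{thm:KM} and \ref{thm:CV}(i). Since $v$ is finite a.e., (b) follows.

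\smallskip\noindent
\textbf{Step 2.} Assuming (b), we construct a solution. Let $u_{0}$ be the function $U$ given by Theorem \ref{thm:CV}(ii) for $\sigma_{1}$ and $q_{1}$. By Lemma \ref{lem:absorb}, we can define
\[
u_{j+1}:=\ell+\G F(u_{j}),\qquad j=0,1,2,\dots.
\]
Since $\nu[u_{0}]\le F(u_{0})=\nu[u_{1}]$ and $\inf u_{0}=0$, Theorem \ref{thm:comparison} gives $u_{0}\le u_{1}$. By induction, it also gives $u_{j}\le u_{j+1}$ for all $j$. We have $u_{0}\le C\cP$, and \eqref{eq:absorb} yields $u_{j+1}\le\frac12u_{j}+C_{0}\cP$. Hence $u_{j}\le C\cP$ with $C$ independent of $j$.

The limit $u=\lim_{j\to\infty}u_{j}$ is thus a positive $p$-superharmonic function with $\ell\le u\le C\cP$. Theorem \ref{thm:compact} and monotone convergence show that $\nu[u]=F(u)$. Another application of Theorem \ref{thm:comparison} gives $u_{j+1}\le\ell+\G F(u)$ for all $j$, and hence $\inf u=\ell$. So $u$ is a solution, and $u\approx\cP$ by \eqref{eq:lower}.

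\smallskip\noindent
\textbf{Step 3.} Assuming (b), we compare a subsolution $w$ with a supersolution $v$. By Theorem \ref{thm:KM} and \eqref{eq:absorb},
\[
w\le\ell+c_{K}\W F(w)\le\tfrac12w+C_{0}\cP .
\]
Together with \eqref{eq:lower}, this gives $w\le Cv$ a.e., and hence everywhere. We finish with the usual scaling argument for sublinear problems (cf.\ \cite{PV,SHS}). Let $\Lambda$ be the least number in $[1,\infty)$ such that $w\le\Lambda v$ in $\R^{n}$. Put $q=\max_{m}q_{m}$ and $\theta=q/(p-1)<1$. Then
\[
\nu[w]\le F(w)\le\Lambda^{q}F(v)\le\Lambda^{q}\nu[v]=\nu[\Lambda^{\theta}v],
\qquad \inf w\le\ell\le\inf(\Lambda^{\theta}v).
\]
Theorem \ref{thm:comparison} gives $w\le\Lambda^{\theta}v$. Therefore $\Lambda=1$, that is, $w\le v$. In particular, the solution from Step 2 is the only one, and it lies between all subsolutions and all supersolutions.
\end{proof}

\section{Dirichlet problems with signed measure data}\label{sec:dirichlet}

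Let $\Omega\subset\R^{n}$ be a bounded open set, and let $\mu$ be a finite signed Radon measure on $\Omega$. We consider the problem
\begin{equation}\label{eq:dirichlet}
-\Delta_{p}u=\mu\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega .
\end{equation}
A measure is called \emph{diffuse} if it vanishes on sets of zero $p$-capacity. Write $\mu=\mu_{0}+\mu_{s}$, where $\mu_{0}$ is diffuse and $\mu_{s}$ is concentrated on a set of zero $p$-capacity. The positive and negative parts of $\mu$ are $\mu^{\pm}=\mu_{0}^{\pm}+\mu_{s}^{\pm}$. Measures on $\Omega$ are extended by zero to $\R^{n}$, and Sobolev functions are identified with their quasicontinuous representatives.

We use one of the equivalent definitions in \cite[Section 2]{DMOP}.

\begin{Def}\label{def:renorm}
Let $u$ be measurable and finite a.e.\ in $\Omega$. Suppose that $T_{k}u\in W_{0}^{1,p}(\Omega)$ for all $k>0$ and that $|Du|^{p-1}\in L^{r}(\Omega)$ for all $r<n/(n-1)$. Then $u$ is a \emph{renormalized solution} of \eqref{eq:dirichlet} if there are finite nonnegative diffuse measures $\lambda_{k}^{\pm}$, concentrated on $\{u=\pm k\}$, with the following two properties. First, $\int\varphi\,d\lambda_{k}^{\pm}\to\int\varphi\,d\mu_{s}^{\pm}$ as $k\to\infty$ for all bounded $\varphi\in C(\Omega)$. Second, for all $k>0$ and all $\varphi\in W_{0}^{1,p}(\Omega)\cap L^{\infty}(\Omega)$,
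\begin{equation}\label{eq:renorm}
\int_{\Omega}A(\nabla T_{k}u)\cdot\nabla\varphi\,dx
=\int_{\{|u|<k\}}\varphi\,d\mu_{0}+\int_{\Omega}\varphi\,d\lambda_{k}^{+}-\int_{\Omega}\varphi\,d\lambda_{k}^{-}.
\end{equation}
\end{Def}

Dal Maso, Murat, Orsina and Prignet \cite{DMOP} proved that renormalized solutions exist and are finite q.e.

\begin{Thm}\label{thm:dirichlet}
Let $1<p<n$, and let $\Omega\subset\R^{n}$ be a bounded open set. For every finite signed Radon measure $\mu$ on $\Omega$, problem \eqref{eq:dirichlet} has exactly one renormalized solution.
\end{Thm}

We need the theorem of Kilpel\"ainen, Kuusi and Tuhola-Kujanp\"a\"a \cite{KKT} that $p$-superharmonic functions are local renormalized solutions, in the following form (see also \cite[Section 3]{PV}). Let $w\ge0$ be $p$-superharmonic in $\R^{n}$, and let $\omega_{0}$ be the diffuse part of $\nu[w]$. If $f\in W^{1,p}(\R^{n})\cap L^{\infty}(\R^{n})$ has compact support and vanishes q.e.\ on $\{w\ge k\}$ for some $k$, then
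\begin{equation}\label{eq:KKT}
\int A(Dw)\cdot\nabla f\,dx=\int f\,d\omega_{0}.
\end{equation}

The next lemma shows that, at high levels, every renormalized solution is close to one and the same entire function.

\begin{Lem}\label{lem:asymptotic}
Let $u$ be a renormalized solution of \eqref{eq:dirichlet}, and let $w=\G\mu^{+}$. Then $u\le w$ a.e.\ in $\Omega$. Moreover, as $k\to\infty$,
\[
\frac1k\int_{\Omega}|\nabla T_{k}(u_{+})|^{p}\,dx\to\mu_{s}^{+}(\Omega),\qquad
\frac1k\int_{\Omega}|\nabla T_{k}(u_{+})-\nabla T_{k}w|^{p}\,dx\to0 .
\]
\end{Lem}

\begin{proof}
\textbf{Step 1.} We prove that $u\le w$. For a positive integer $k$, put
\[
w_{k}=\G(\mu_{0}^{+}+\lambda_{k}^{+}),\qquad f=(T_{k}u-T_{k}w_{k})_{+}.
\]
Since $0\le f\le T_{k}(u_{+})$, we have $f\in W_{0}^{1,p}(\Omega)\cap L^{\infty}(\Omega)$. The zero extension of $f$ vanishes on $\{w_{k}\ge k\}$, and $\nu[w_{k}]$ is diffuse. Subtracting \eqref{eq:KKT} from \eqref{eq:renorm}, we get
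\[
\int_{\{f>0\}}\E(\nabla T_{k}u,\nabla T_{k}w_{k})\,dx
=\int_{\{|u|<k\}}f\,d\mu_{0}-\int_{\Omega}f\,d\mu_{0}^{+}-\int_{\Omega}f\,d\lambda_{k}^{-}\le0 .
\]
Hence $\nabla f=0$, so $f=0$ and $T_{k}u\le w_{k}$ a.e.\ in $\Omega$. The measures $\mu_{0}^{+}+\lambda_{k}^{+}$ converge weakly to $\mu^{+}$ in $\R^{n}$. By Corollary \ref{cor:green}, a subsequence of $\{w_{k}\}$ converges to $w$ a.e. Thus $u\le w$ a.e.\ in $\Omega$.

\smallskip\noindent
\textbf{Step 2.} Put $a_{k}=T_{k}(u_{+})$, $b_{k}=T_{k}w$ and $\alpha=\mu_{s}^{+}(\Omega)$. We claim that
\begin{equation}\label{eq:three}
\begin{gathered}
\lim_{k\to\infty}\frac1k\int_{\Omega}|\nabla a_{k}|^{p}\,dx=\alpha,\qquad
\limsup_{k\to\infty}\frac1k\int_{\Omega}|\nabla b_{k}|^{p}\,dx\le\alpha,\\
\lim_{k\to\infty}\frac1k\int_{\Omega}A(\nabla a_{k})\cdot\nabla b_{k}\,dx=\alpha .
\end{gathered}
\end{equation}
The functions $a_{k}/k$ and $b_{k}/k$ take values in $[0,1]$ and tend to zero q.e. Hence their integrals against any fixed finite diffuse measure tend to zero. Also, $\lambda_{k}^{+}(\Omega)\to\alpha$. The first limit therefore follows from \eqref{eq:renorm} with $\varphi=a_{k}/k$.

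For the second, take $0\le\eta\in C_{c}^{\infty}(\R^{n})$ with $\eta=1$ on $\Omega$. Identity \eqref{eq:KKT} with $f=(1-b_{k}/k)\eta$ reads
\[
\frac1k\int\eta|\nabla b_{k}|^{p}\,dx
=\int\Bigl(1-\frac{b_{k}}{k}\Bigr)A(Dw)\cdot\nabla\eta\,dx
-\int_{\Omega}\Bigl(1-\frac{b_{k}}{k}\Bigr)d\mu_{0}^{+}.
\]
The right-hand side tends to $\mu^{+}(\Omega)-\mu_{0}^{+}(\Omega)=\alpha$.

For the third, let $k\ge1$ and take $\varphi=a_{1}b_{k}/k$ in \eqref{eq:renorm}. By Step 1, $a_{k}\le b_{k}$ a.e., and hence q.e., in $\Omega$. So $\varphi=1$ q.e.\ on $\{u=k\}$, while $\varphi=0$ on $\{u\le0\}$. It follows that
\[
\frac1k\int_{\Omega}a_{1}A(\nabla a_{k})\cdot\nabla b_{k}\,dx
=\lambda_{k}^{+}(\Omega)+\int_{\{|u|<k\}}\frac{a_{1}b_{k}}{k}\,d\mu_{0}
-\int_{\Omega}\frac{b_{k}}{k}|\nabla a_{1}|^{p}\,dx\to\alpha .
\]
The factor $a_{1}$ on the left can be removed, because
\[
\frac1k\int_{\Omega}(1-a_{1})|\nabla a_{k}|^{p-1}|\nabla b_{k}|\,dx
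\le\frac1k\|\nabla a_{1}\|_{L^{p}(\Omega)}^{p-1}\|\nabla b_{k}\|_{L^{p}(\Omega)}
=O(k^{\frac1p-1}).
\]
This proves \eqref{eq:three}.

\smallskip\noindent
\textbf{Step 3.} Put $X_{k}=k^{-1/p}\nabla a_{k}$ and $Y_{k}=k^{-1/p}\nabla b_{k}$. It remains to show that $X_{k}-Y_{k}\to0$ in $L^{p}(\Omega;\R^{n})$. This is clear from \eqref{eq:three} if $\alpha=0$. If $\alpha>0$, then
\[
\|X_{k}\|_{L^{p}(\Omega)}^{p-1}\|X_{k}+Y_{k}\|_{L^{p}(\Omega)}
\ge\int_{\Omega}A(X_{k})\cdot(X_{k}+Y_{k})\,dx\to2\alpha .
\]
Thus $\liminf_{k\to\infty}\|X_{k}+Y_{k}\|_{L^{p}(\Omega)}\ge2\alpha^{1/p}$, while the norms of $X_{k}$ and $Y_{k}$ have upper limit at most $\alpha^{1/p}$. The uniform convexity of $L^{p}(\Omega;\R^{n})$ gives the conclusion.
\end{proof}

The remaining argument is of the kind used for the conditional uniqueness results in \cite{DMOP,Gui}.

\begin{proof}[Proof of Theorem \ref{thm:dirichlet}]
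Let $u$ and $v$ be renormalized solutions, and put $S_{k}=|\nabla T_{2k}u|+|\nabla T_{2k}v|$. We apply Lemma \ref{lem:asymptotic} to $u$ and $v$, and then to $-u$ and $-v$ with the datum $-\mu$. As $k\to\infty$, this gives
\begin{equation}\label{eq:close}
\int_{\Omega}S_{k}^{p}\,dx=O(k),\qquad
\int_{\Omega}|\nabla T_{2k}u-\nabla T_{2k}v|^{p}\,dx=o(k).
\end{equation}
Let $\vartheta(r)=\min\{1,(2-|r|)_{+}\}$, and set
\[
\xi_{k}=\vartheta(u/k)\,\vartheta(v/k),\qquad
\varphi_{k}=\xi_{k}\,T_{1}(T_{2k}u-T_{2k}v).
\]
Then $|\nabla\xi_{k}|\le S_{k}/k$. The function $\varphi_{k}\in W_{0}^{1,p}(\Omega)\cap L^{\infty}(\Omega)$ vanishes where $|u|\ge2k$ or $|v|\ge2k$. If we use it in \eqref{eq:renorm} at the level $2k$, the right-hand side is therefore $\int_{\Omega}\varphi_{k}\,d\mu_{0}$ for both $u$ and $v$. We subtract the two identities and use \eqref{eq:alg1} to get
\[
\int_{\{|u-v|<1\}}\xi_{k}\,\E(Du,Dv)\,dx
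\le\frac Ck\int_{\Omega}S_{k}^{p-1}|\nabla T_{2k}u-\nabla T_{2k}v|\,dx .
\]
The right-hand side tends to zero by H\"older's inequality and \eqref{eq:close}. Since $\xi_{k}\to1$ a.e., Fatou's lemma shows that $Du=Dv$ a.e.\ on $\{|u-v|<1\}$.

Consequently $|\nabla\varphi_{k}|\le S_{k}/k$, and $\|\nabla\varphi_{k}\|_{L^{p}(\Omega)}^{p}=O(k^{1-p})$ by \eqref{eq:close}. The Poincar\'e inequality gives $\varphi_{k}\to0$ in $L^{p}(\Omega)$. On the other hand, $\varphi_{k}\to T_{1}(u-v)$ a.e. Hence $u=v$ a.e.\ in $\Omega$.
\end{proof}

\end{document}
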